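# Sums and products of matrices with prescribed Jordan forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when there are matrices in given conjugacy classes with sum zero, over any algebraically closed field, or with product one, over $\mathbb C$. There is no genericity or irreducibility assumption, and the classes are not replaced by their closures. A solution exists exactly when a Schur module recording the Jordan forms occurs in the symmetric algebra of an explicit module indexed by roots. This answers a question recorded as open in Crawley-Boevey's 2006 ICM address.

## 1. Introduction

Following Šter [St1], Shitov [Sh] showed that certain matrices over $\mathbb F_2$ are not the sum of an idempotent and a cube-zero matrix. Similar questions have been studied case by case for square-zero matrices, idempotents and other summands; see, for example, [WW, Bo, dSP]. Over an algebraically closed field they are all instances of one problem.

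**Problem.** Given conjugacy classes $C_1,\dots,C_k$ of $n\times n$ matrices, are there $A_i\in C_i$ with
$$A_1+\dots+A_k=0\quad(+),\qquad\text{or with}\qquad A_1\cdots A_k=1\quad(\times)\,?$$

### Previous results

Two variants have been solved.

* **Closures.** Crawley-Boevey [CB4] solved both problems with each $C_i$ replaced by its Zariski closure. This settles the Problem for diagonalizable classes. For nilpotent classes it gives no information, since every closure contains $0$.
* **Irreducible solutions.** This is the Deligne–Simpson problem; see [Ko] for the work of Simpson, Katz and Kostov. The additive case was solved in [CB3]. In the multiplicative case, a sufficient condition was proved in [CS]. Its necessity was proved by Crawley-Boevey and Hubery [CHu] and by Shu [Shu]. These results settle the Problem when the eigenvalues force every solution to be irreducible.

Of the Problem itself, Crawley-Boevey wrote: "In full generality these problems seem to be open" [CB5, §4]. To my knowledge this has remained so. The difficulty is to control the Jordan forms of extensions of irreducible solutions.

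### The theorem

For $(+)$ let $K$ be any algebraically closed field. For $(\times)$ let $K=\mathbb C$ and let the classes be invertible.

For each $i$ choose scalars $\xi_{i1},\dots,\xi_{iw_i}$, nonzero in case $(\times)$, such that $\prod_j(t-\xi_{ij})$ annihilates $C_i$. List them so that **equal scalars are consecutive**.

Consider integer arrays $\beta=(m_{ij})$, with $1\le i\le k$ and $1\le j\le w_i$, whose $k$ rows have a common sum $|\beta|$. Put
$$(\beta,\beta')=\sum_{i,j}m_{ij}m'_{ij}-(k-2)|\beta||\beta'|.$$
The coordinates $\beta_0=|\beta|$ and $\beta_{ij}=\sum_{l>j}m_{il}$ identify these arrays with $\mathbb Z^I$. Here $I$ is the vertex set of the star with centre $0$ and arms $[i,1],\dots,[i,w_i-1]$. The form becomes the Cartan form of the star.

Let $e_v$ be the coordinate vectors. Let $W$ be the group generated by the reflections $s_v\beta=\beta-(\beta,e_v)e_v$; thus $s_{[i,j]}$ swaps $m_{ij}$ and $m_{i,j+1}$. The *real roots* are the $W$-images of the $e_v$. The *positive imaginary roots* are the $W$-images of the elements of
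$$\mathcal F=\{\gamma\in\mathbb N^I\setminus 0:\ (\gamma,e_v)\le0\text{ for all }v\}.$$
Elements of $\mathcal F$ automatically have connected support containing $0$, since the form is positive definite on each arm.

Define
$$\tau(\beta)=\sum m_{ij}\xi_{ij}\ \text{ in case }(+),\qquad \tau(\beta)=\prod\xi_{ij}^{m_{ij}}\ \text{ in case }(\times).$$
Call $\beta$ *balanced* if $\tau(\beta)$ is $0$, respectively $1$. Let $J=\{[i,j]:\xi_{ij}=\xi_{i,j+1}\}$. Call $\beta$ *ordered* if $m_{ij}\ge m_{i,j+1}$ for all $[i,j]\in J$, that is, if $(\beta,e_v)\le 0$ for all $v\in J$.

Let $L=L_1\times\dots\times L_k$, where $L_i$ has one factor $\mathrm{GL}_r(\mathbb C)$ for each maximal run of $r$ equal scalars in the $i$th list. An ordered array $\beta$ is a dominant weight of $L$. Write $V(\beta)$ for the irreducible $L$-module with this highest weight.

Let $\Phi$ be the set of balanced ordered roots with $|\beta|>0$. Their entries are nonnegative, because permuting a row gives another positive root. So there are only finitely many of each size. Put
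$$N=\bigoplus_{\beta\in\Phi}V(\beta)=N_{\rm re}\oplus N_{\rm im},$$
where the two summands collect the real and the imaginary roots.

Finally, the classes determine an ordered array $\alpha$ with $|\alpha|=n$. If $\xi_{ij}$ is the $r$th term of its run, the $(i,j)$ entry of $\alpha$ is the number of Jordan blocks of $C_i$ with eigenvalue $\xi_{ij}$ and size at least $r$. Equivalently, $\alpha_{ij}=\operatorname{rank}\prod_{l\le j}(A_i-\xi_{il})$ for $A_i\in C_i$. Thus $V(\alpha)$ is the tensor product of the Schur modules of the transposed Jordan partitions.

**Theorem 1.1.** *The following are equivalent.*

1. *There are $A_i\in C_i$ satisfying $(+)$, respectively $(\times)$.*
2. *$V(\alpha)$ occurs in $\operatorname{Sym}N$.*
3. *$V(\alpha)$ occurs in $\operatorname{Sym}(N_{\rm re})\otimes(\mathbb C\oplus N_{\rm im})$.*

Only the finitely many roots with $|\beta|\le n$ matter. The criterion involves no cancellation and no root multiplicities.

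**Example.** Consider sums $A$ of two square-zero matrices. The star has type $D$, so its roots have size at most $2$. Let $H_a$ be the standard module of the factor of $L_3$ belonging to the eigenvalue $a$. Then
$$N|_{L_3}=H_0^{\oplus4}\oplus\bigoplus_{\{a,-a\},\,a\ne-a}H_a\otimes H_{-a}\oplus\bigoplus_{2a=0}\textstyle\bigwedge^2H_a .$$
The Cauchy and Littlewood identities now recover the known answer [WW, Bo]. The nilpotent part of $A$ is arbitrary. For $a\neq -a$, the Jordan blocks at $a$ and $-a$ must match. In characteristic $2$, the blocks at $a\ne0$ must have even size.

### Consequences

**Corollary 1.2.** *Let $g_i=\prod_j(t-\xi_{ij})$ for $i<k$, and let $C_k$ be the class of $-A$ (respectively $A^{-1}$). Then $A$ is a sum (respectively product) of matrices $X_1,\dots,X_{k-1}$ with $g_i(X_i)=0$ if and only if the Schur module of $C_k$ occurs in $(\operatorname{Sym}N)|_{L_k}$.*

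This characterizes, over $K$, the sums of an idempotent and a nilpotent of any given index, the sums of three idempotents, and the sums of three square-zero matrices.

The next result is an analogue, for finite general linear groups, of the relation between Horn's problem and tensor products. Let $\mathcal U_\mu$ be the unipotent character of $\mathrm{GL}_n(\mathbb F_q)$ indexed by the partition $\mu$, with $\mathcal U_{(n)}$ trivial. Write $\mu'$ for the transposed partition.

**Corollary 1.3.** *For partitions $\mu^1,\dots,\mu^k$ of $n$, any algebraically closed field $K$ and any prime power $q$, the following are equivalent.*

1. *Some nilpotent matrices over $K$ of Jordan types $(\mu^1)',\dots,(\mu^k)'$ have sum $0$.*
2. *Some complex unipotent matrices of these types have product $1$.*
3. *$\mathcal U_{\mu^1}\otimes\dots\otimes\mathcal U_{\mu^k}$ contains the trivial character.*

Section 7 also returns to Shitov's questions over $\mathbb F_2$.

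**Method.** We translate the Problem into one about modules, as in [CB3, CS], and attach a Kac–Moody algebra to the composition factors. Necessity adapts Lusztig's Euler characteristic construction [L1, §12]. Sufficiency adapts the generic extensions of Kashiwara and Saito [KS], with arbitrary simple modules in place of the vertex simples.

## 2. Modules and roots

A *module* $M$ consists of finite-dimensional spaces $M_v$ for $v\in I$ and maps
$$x_{ij}:M_{ij}\to M_{i,j-1},\qquad y_{ij}:M_{i,j-1}\to M_{ij},$$
where $M_{i0}=M_0$ and $M_{iw_i}=0$. We require
$$\xi_{ij}+y_{ij}x_{ij}=\xi_{i,j+1}+x_{i,j+1}y_{i,j+1}\qquad(1\le j<w_i),\tag{2.1}$$
and that the maps $A_i=\xi_{i1}+x_{i1}y_{i1}$ satisfy $(+)$, respectively $(\times)$.

These are the modules over an algebra $\Lambda$. In case $(+)$ it is the deformed preprojective algebra with parameters $-\tau(e_v)$. In case $(\times)$, after dividing $y_{ij}$ by $\xi_{ij}$, it is the multiplicative preprojective algebra with parameters $\tau(e_v)^{-1}$. The invertibility conditions of [CS] follow from (2.1) by induction from the ends of the arms. The algebra is defined for every homomorphism $\tau$ from $\mathbb Z^I$ to $K$, respectively $K^*$.

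Write $[M]\in\mathbb N^I$ for the dimension vector, and $\hom$, $\operatorname{ext}$ for the dimensions of $\operatorname{Hom}$, $\operatorname{Ext}^1$. Put $p(\beta)=1-\frac12(\beta,\beta)$. We use the following known results.

**(F1)** $\operatorname{ext}(M,M')=\hom(M,M')+\hom(M',M)-([M],[M'])$. See [CB1, Lemma 1], whose proof does not depend on the deformation parameter, and [CS, Theorem 1.6].

**(F2)** If $e_v$ is not balanced, the module categories for $\tau$ and $\tau\circ s_v$ are equivalent, by a functor acting as $s_v$ on dimension vectors. See [CHo, Theorem 5.1] and [CS, Theorem 1.7].

**(F3)** Dimension vectors of modules are balanced. Those of simple modules are positive roots. See [CB2, Theorem 1.2] and [CS, Lemma 1.5, Theorem 1.8].

**(F4)** Let $\gamma\in\mathcal F$ be balanced. Suppose $p(\gamma)>\sum p(\beta_t)$ for every decomposition $\gamma=\sum\beta_t$ into two or more balanced positive roots. Then there are infinitely many non-isomorphic simple modules of dimension vector $\gamma$. See [CB2, Theorem 1.2] and [CS, Theorems 1.1, 1.10, 1.11].

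**(F5)** Let $\gamma\in\mathcal F$, and suppose $p(\gamma)\le\sum p(\beta_t)$ for some decomposition into two or more positive roots. By [CB2, Theorem 8.1] with parameter zero, one of the following holds. Here $\delta$ is the minimal positive imaginary root of an extended Dynkin subgraph.

* (I) $\gamma=m\delta$ with $m\ge2$.
* (II) $\gamma$ has coordinate $1$ at two adjacent vertices.
* (III) $\gamma$ restricts to $m\delta$ on that subgraph, with $m\ge 2$. The subgraph is joined to the rest of the support by a single edge $uv$, with $\delta_u=1$ and $\gamma_v=1$.

A simple module $T$ is *rigid* if $\operatorname{ext}(T,T)=0$. By (F1) and (F3), $[T]$ is a real root if $T$ is rigid and an imaginary root otherwise. If $e_v$ is balanced, in particular if $v\in J$, there is a rigid simple module $S_v$ with $[S_v]=e_v$.

Call $M$ *strict* if $\hom(S_j,M)=\hom(M,S_j)=0$ for all $j\in J$.

**Lemma 2.1.** *Condition 1 of Theorem 1.1 holds if and only if there is a strict module of dimension vector $\alpha$. The only simple modules $T$ with $T_0=0$ are the $S_j$, $j\in J$.*

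*Proof.* Given a solution, let $M_{ij}$ be the image of $\prod_{l\le j}(A_i-\xi_{il})$. Let $x_{ij}$ be the inclusion and $y_{ij}=A_i-\xi_{ij}$. The $x_{ij}$ are injective and the $y_{ij}$ surjective, so $M$ is strict.

Conversely, let $M$ be a module. Fix an arm and omit the index $i$. By (2.1), the endomorphisms $X_j=\xi_{j+1}+x_{j+1}y_{j+1}$ of the spaces $M_j$ are intertwined by the maps $x$ and $y$.

Suppose $x_jz_j=0$ with $z_j\neq0$. Then $X_jz_j=\xi_jz_j$. Put $z_l=y_l\cdots y_{j+1}z_j$, and take the largest $l$ with $z_l\ne0$. Then $\xi_jz_l=X_lz_l=\xi_{l+1}z_l$. Since equal scalars are consecutive, $\xi_j=\dots=\xi_{l+1}$. Also $x_lz_l=0$: for $l>j$ this vector is $(X_{l-1}-\xi_l)z_{l-1}$. Thus $z_l$ spans a submodule $S_{[i,l]}$ with $[i,l]\in J$. This also proves the last assertion of the lemma.

So in a strict module all the $x_j$ are injective. By transposition, all the $y_j$ are surjective. Hence
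$$\prod_{l\le j}(A-\xi_l)=x_1\cdots x_jy_j\cdots y_1$$
has rank $\dim M_j$. These ranks determine the class of $A$. ∎

**Lemma 2.2.**

(a) *A nonzero $\gamma\in\mathbb Z^I$ is a positive imaginary root if and only if $W\gamma\subseteq\mathbb N^I$.*

(b) *Let $\gamma=\sum\beta_t$ be a nonempty sum of positive roots, with $(\gamma,\beta_t)\le0$ whenever $\beta_t$ is real. Then $\gamma$ is an imaginary root.*

(c) *If $\gamma,\gamma'\in\Phi$ are imaginary, every constituent of $V(\gamma)\otimes V(\gamma')$ is $V(\gamma'')$ for some imaginary $\gamma''\in\Phi$.*

*Proof.* (a) The group $W$ preserves the set of positive imaginary roots. Conversely, an element of least height in $W\gamma$ lies in $\mathcal F$.

(b) Use induction on height. If $\gamma\notin\mathcal F$, choose $v$ with $(\gamma,e_v)>0$. No $\beta_t$ equals $e_v$, so all the $s_v\beta_t$ are positive. The inductive hypothesis applies to $s_v\gamma$.

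(c) The weights of $V(\gamma)$ lie in $\gamma+\mathbb Z^J$ and in the convex hull of $W\gamma$. So they are balanced, and they are positive imaginary roots by (a). The same holds for $V(\gamma')$. By (a) again, it holds for sums of such weights. ∎

Part (c) shows that conditions 2 and 3 of Theorem 1.1 are equivalent. It also shows that repeating the imaginary summands of $N$ does not change the set of constituents of $\operatorname{Sym}N$.

## 3. An auxiliary Kac–Moody algebra

A *frame* consists of a finite set $B=R\sqcup Y$, modules $T_b$ for $b\in B$, and a graph $\Gamma$ on $B$ without loops, such that:

* the $T_a$ with $a\in R$ are pairwise non-isomorphic rigid simple modules and include all the $S_j$, so that $J\subseteq R$;
* each $T_b$ with $b\in Y$ is a nonzero direct sum of copies of one non-rigid simple module;
* a vertex $a\in R$ is joined to each $b\ne a$ by $\operatorname{ext}(T_a,T_b)$ edges.

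The edges inside $Y$ are arbitrary.

Give $\mathbb Z^B$ the Cartan form of $\Gamma$, and define $\varphi:\mathbb Z^B\to\mathbb Z^I$ by $\varphi(b)=[T_b]$. By (F1),
$$(a,d)=(\varphi a,\varphi d)\qquad(a\in R,\ d\in\mathbb Z^B).\tag{3.1}$$
So for $a\in R$, the map $\varphi$ intertwines $s_a$ with the reflection in the real root $\varphi a$, which belongs to $W$. Let $W_R=\langle s_a:a\in R\rangle$.

Take the complex Kac–Moody algebra of $\Gamma$, with Chevalley generators $E_b,F_b$. Let $\mathfrak n$ be the subalgebra generated by the $F_b$, graded by $\deg F_b=b$. By the Gabber–Kac theorem [Kac, Theorem 9.11], $U=U(\mathfrak n)$ is defined by the Serre relations
$$(\operatorname{ad}F_a)^{1-(a,b)}F_b=0\qquad(a\ne b).$$

Write $\mathfrak n=\mathfrak n_J\oplus\mathfrak u$. Here $\mathfrak n_J$ collects the degrees in $\mathbb Z^J$, and the ideal $\mathfrak u$ collects the others. For $j\in J$, the operators $\operatorname{ad}E_j$ and $\operatorname{ad}F_j$ act locally nilpotently on $\mathfrak u$. Let the diagonal torus of $L$ act in degree $d$ with weight $\varphi d$. By (3.1) these actions are compatible, and they make $\mathfrak u$ a direct sum of finite-dimensional $L$-modules.

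Put
$$\overline U=U\Big/\sum_{j\in J}(F_jU+UF_j).$$

**Lemma 3.1.** *$\overline U_d\ne0$ if and only if $\operatorname{Sym}\mathfrak u$ has a highest weight vector of degree $d$. Such a vector generates $V(\varphi d)$.*

*Proof.* By the Poincaré–Birkhoff–Witt theorem, $U/U\mathfrak n_J\cong U(\mathfrak u)$, and left multiplication by $\mathfrak n_J$ becomes the adjoint action. Symmetrization identifies $U(\mathfrak u)$ with $\operatorname{Sym}\mathfrak u$ as a graded $L$-module. So $\overline U$ is the space of $\mathfrak n_J$-coinvariants of $\operatorname{Sym}\mathfrak u$. By complete reducibility, this is isomorphic to the graded space spanned by the highest weight vectors. ∎

**Lemma 3.2.** *The module $\mathfrak u$ is a direct sum of modules $V(\beta)$ with $\beta\in\Phi$. Each real $\beta$ occurs at most once.*

*Proof.* Let $d$ be a positive root of $\Gamma$. Apply height-reducing reflections $s_a$ with $a\in R$. We reach either a vertex $a\in R$, or a positive root $d'$ with $(d',a)\le0$ for all $a\in R$.

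In the second case $\varphi d'$ is imaginary by Lemma 2.2(b), and hence so is $\varphi d$.

In the first case $d=wa$ with $w\in W_R$. Then $\varphi d$ is a real root and $\dim\mathfrak n_d=1$. Suppose that $d_1$ is a root with $\varphi d_1=\varphi d$. The root $c=w^{-1}d_1$ has $\varphi c=\varphi a$, so it is positive. By (3.1), $(c,a)=2$, which forces $c_a\ge1$. Now $c-a\in\mathbb N^B$ and $\varphi(c-a)=0$. Thus $c=a$ and $d_1=d$.

Finally, let $d$ be the degree of a highest weight vector of $\mathfrak u$. Then $\varphi d$ is ordered. It is balanced by (F3), and $|\varphi d|>0$ by Lemma 2.1. ∎

## 4. Necessity

Let $M$ be strict with $[M]=\alpha$. Choose a filtration $0=M^0\subset\dots\subset M^h=M$ in which each layer $M^t/M^{t-1}$ is a whole isotypic component of the socle of $M/M^{t-1}$.

Define a frame as follows. The set $R$ indexes the $S_j$ and the rigid composition factors of $M$. The set $Y$ has one element $b$ for each layer made of non-rigid simples, and $T_b$ is that layer. Join any two elements of $Y$ by one edge.

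Let $d_a$ be the multiplicity of $T_a$ in $M$ for $a\in R$, and let $d_b=1$ for $b\in Y$. Then $\varphi d=\alpha$. We shall show that $\overline U_d\ne0$. Lemmas 3.1, 3.2 and 2.2(c) then give condition 3 of the theorem.

For a word $\mathbf b=b_1\cdots b_l$ of content $d$, let $\mathrm{Fl}(\mathbf b)$ be the variety of increasing chains of submodules from $0$ to $M$ with successive quotients isomorphic to $T_{b_1},\dots,T_{b_l}$. Put
$$\Delta(\mathbf b)=\chi(\mathrm{Fl}(\mathbf b)),$$
where $\chi$ is the compactly supported $\ell$-adic Euler characteristic. We use only that $\chi$ is additive, and multiplicative on Zariski locally trivial bundles. This holds in every characteristic. Regard $\Delta$ as a linear form on the degree $d$ part of the free algebra on the $F_b$.

**The form $\Delta$ is nonzero.** Take the word read from our filtration, writing $c$ letters $a$ for a rigid layer $T_a^{\oplus c}$. A module all of whose composition factors are a fixed rigid simple is semisimple. So, by induction on $t$, every chain for this word passes through every $M^t$. The variety is therefore a product of complete flag varieties, and $\chi>0$.

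**It vanishes on words that begin or end with some $j\in J$.** For these words the variety is empty, since $M$ is strict.

**It vanishes on the Serre relations.** If $a\in Y$, then $d_a=1$, so the relation for $(a,b)$ contributes in degree $d$ only when $(a,b)=0$. In that case $b\in R$, and the relation agrees up to sign with the one for $(b,a)$. We may therefore assume $a\in R$. Put $T=T_a$ and $r=1-(a,b)$. For words $\mathbf u,\mathbf v$ of the appropriate total content, we must prove
$$\sum_{i=0}^r\frac{(-1)^i}{i!\,(r-i)!}\,\Delta(\mathbf u\,a^i\,b\,a^{r-i}\,\mathbf v)=0.\tag{4.1}$$

Merge the middle $r+1$ steps of each chain into a single step. Let $X$ be the constructible set of chains obtained in this way, for all $i$ together. Fix a point of $X$, and let $D$ be its middle subquotient. Let $D^-$ be the sum of the submodules of $D$ isomorphic to $T$. Let $D^+$ be the intersection of the kernels of all maps $D\to T$.

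A refinement of type $a^iba^{r-i}$ consists of submodules $D'\subseteq D''$ with
$$D'\cong T^{\oplus i},\qquad D''/D'\cong T_b,\qquad D/D''\cong T^{\oplus(r-i)},$$
together with composition series of $D'$ and $D/D''$. We have $D'\subseteq D^-$ and $D^+\subseteq D''$. Since $T$ is not a composition factor of $T_b$, it follows that
$$D''=D'+D^+,\qquad D'=D^-\cap D''.$$
At least one refinement exists, so $D^+/(D^+\cap D^-)\cong T_b$. Consequently the pairs $(D',D'')$ correspond exactly to the submodules $D'$ of length $i$ with $D^+\cap D^-\subseteq D'\subseteq D^-$.

Let $D^+\cap D^-$ have length $c$, and let $D^-$ have length $c+s$. The refinements of type $a^iba^{r-i}$ then have Euler characteristic
$$i!\,(r-i)!\binom{s}{i-c}.$$
Moreover $\hom(T,D)=c+s$, $\hom(D,T)=r-c$, and $([T],[D])=2r+(1-r)=r+1$. By (F1),
$$0\le\operatorname{ext}(T,D)=s-1.$$
Hence $\sum_i(-1)^i\binom s{i-c}=0$.

It remains to sum over $X$. Let $\mathfrak m$ be the annihilator of $T$, so that $\Lambda/\mathfrak m=\operatorname{End}_K T$. Then $D^-=\{z:\mathfrak mz=0\}$ and $D^+=\mathfrak mD$. These are a kernel and an image of linear maps that vary algebraically with the chain. So $X$ has a finite partition into locally closed pieces on which $D^-$, $D^+$ and their intersection are subbundles.

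Submodules of a $\Lambda/\mathfrak m$-module correspond to subspaces of its image under a fixed primitive idempotent. Hence, over each piece, the refinements form a tower of Grassmann bundles. This proves (4.1).

Thus $\Delta$ is a nonzero linear form on $\overline U_d$, and necessity is proved. ∎

## 5. Constructing strict modules

In this section the $T_b$, $b\in B$, are **pairwise non-isomorphic simple modules**, and any two distinct vertices $a,b$ are joined by $\operatorname{ext}(T_a,T_b)$ edges. Call $d\in\mathbb N^B$ *admissible* if $d_b\le1$ for all $b\in Y$. If $d+a$ is admissible, then
$$(d,a)=(\varphi d,\varphi a),\tag{5.1}$$
because either $a\in R$ or $d_a=0$.

**Proposition 5.1.** *If $d$ is admissible and $\overline U_d\ne0$, there is a strict module of dimension vector $\varphi d$.*

We prove this by showing that generic extensions obey the same rules as a crystal.

### The crystal

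Let $\mathcal B$ be the crystal $B(\infty)$ of $\Gamma$. It has operators $f_a,f_a^*$, which raise the degree by $a$, and functions $\varepsilon_a,\varepsilon_a^*$. It is generated under the $f_a$ by an element $1$ of degree zero, on which all these functions vanish.

The crystal indexes the canonical basis of $U$. The basis elements with $\varepsilon_a>0$ span $F_aU$, and those with $\varepsilon_a^*>0$ span $UF_a$; see [Ka1] and [L2, §14.3]. So if $\overline U_d\neq0$, then
$$\text{some element of $\mathcal B$ of degree $d$ has }\varepsilon_j=\varepsilon_j^*=0\text{ for all }j\in J.\tag{5.2}$$

For $Z\in\mathcal B$ of degree $d$, put
$$\kappa_a(Z)=\varepsilon_a(Z)+\varepsilon_a^*(Z)-(d,a).$$
This is nonnegative. The following rules hold, as do the rules obtained by exchanging starred and unstarred symbols.

* **(R1)** $\varepsilon_c^*(f_aZ)=\varepsilon_c^*(Z)+1$ if $c=a$ and $\kappa_a(Z)=0$. Otherwise $\varepsilon_c^*(f_aZ)=\varepsilon_c^*(Z)$.
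* **(R2)** If $\kappa_a(Z)=0$, then $f_aZ=f_a^*Z$.
* **(R3)** If $a\ne c$ or $\kappa_a(Z)\ge2$, then $f_af_c^*Z=f_c^*f_aZ$.
* **(R4)** If $a\in R$ and $\kappa_a(Z)\le1$, then $\kappa_a(f_aZ)=0$.

These are standard consequences of the tensor product rule and Kashiwara's embedding $B(\infty)\to B(\infty)\otimes B_a$ [Ka2, Theorem 2.2.1]. See also [KS, §3.2] and [TW, Proposition 1.4].

### Generic extensions

For modules $M,M'$, the blocks $z$ for which $\left(\begin{smallmatrix}M&z\\0&M'\end{smallmatrix}\right)$ is a module form a vector space, the space of *cocycles*. Its dimension is
$$\operatorname{ext}(M',M)+\sum_v\dim M_v\dim M'_v-\hom(M',M).$$
By (F1) this equals
$$\hom(M,M')+\langle[M],[M']\rangle,\tag{5.3}$$
where $\langle\beta,\beta'\rangle=\sum_v\beta_v\beta'_v-(\beta,\beta')$ is bilinear.

Consider the variety of module structures of dimension vector $\varphi d$. A *family of degree $d$* is an irreducible closed subset $Z$ that is stable under base change, and whose general member has composition multiplicities $d$. Let $\varepsilon_a(Z)$ and $\varepsilon_a^*(Z)$ be the generic values of $\hom(M,T_a)$ and $\hom(T_a,M)$. Let $Z^\circ$ be a stable dense open subset on which all these generic properties hold.

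Suppose $d+a$ is admissible. Define $\kappa_a(Z)$ by the same formula as before. By (F1) and (5.1),
$$\kappa_a(Z)=\operatorname{ext}(T_a,M)=\operatorname{ext}(M,T_a)\qquad(M\in Z^\circ).$$

By (5.3), the modules $\left(\begin{smallmatrix}M&z\\0&T_a\end{smallmatrix}\right)$ with $M\in Z^\circ$ form a vector bundle over $Z^\circ$. The split ones form a subbundle of corank $\kappa_a(Z)$. Let $f_aZ$ be the closure of the set of modules isomorphic to a member of this bundle. It is a family of degree $d+a$, and shrinking $Z^\circ$ does not change it. Define $f_a^*Z$ in the same way, using $\left(\begin{smallmatrix}T_a&z\\0&M\end{smallmatrix}\right)$.

**Lemma 5.2.** *Families satisfy (R1)–(R4) and the exchanged rules, whenever the degrees involved are admissible.*

*Proof.* The exchanged rules have dual proofs, so we treat the rules as stated.

Let $0\to M\to M'\to T_a\to0$ be exact. The map $\operatorname{Hom}(T_c,M')\to\operatorname{Hom}(T_c,T_a)$ has kernel $\operatorname{Hom}(T_c,M)$. It is nonzero exactly when $c=a$ and the sequence splits. The general sequence splits exactly when $\kappa_a(Z)=0$. This proves (R1).

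In (R2), both families are the closure of the set of modules isomorphic to some $M\oplus T_a$.

If $T_a$ is rigid, then $\hom(M',T_a)=\hom(M,T_a)+1$. Together with (R1), this gives $\kappa_a(f_aZ)=\max(\kappa_a(Z)-1,0)$. This proves (R4).

For (R3), let $P$ be the variety of modules
$$\begin{pmatrix}T_c&u&h\\0&M&z\\0&0&T_a\end{pmatrix},\qquad M\in Z^\circ.$$
If $a\neq c$, put $P_1=P_2=P$. If $a=c$, let $P_1$ and $P_2$ be the open subsets on which $u$, respectively $z$, is nonsplit.

Let $M_u$ be the submodule given by the first two blocks. On $P_1$ we have $\hom(M_u,T_a)=\hom(M,T_a)$, which is constant. By (5.3), $P_1$ is a vector bundle over a dense open subset of the bundle defining $f_c^*Z$. Its fibres consist of all cocycles for the pair $M_u,T_a$. So $P_1$ is irreducible, and its saturation under base change is dense in $f_af_c^*Z$.

Symmetrically, $P_2$ is irreducible, and its saturation is dense in $f_c^*f_aZ$. Both sets are open in $P$, so it suffices to show that they meet.

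This is clear if $a\ne c$. Let $a=c$, and fix $M$ and a nonsplit $u$. The linear map $(h,z)\mapsto z$ on cocycles has as kernel the cocycles for the pair $T_a,T_a$. Since $\hom(T_a,T_a)=1$, formula (5.3) shows that its image has codimension one in the cocycles for $M,T_a$. The split cocycles have codimension $\kappa_a(Z)\ge2$. So the image contains a nonsplit $z$. ∎

### Proof of Proposition 5.1

Let the operators act simultaneously on pairs consisting of a crystal element and a family. Start from the pair $(1,\{0\})$. Let $\mathcal P_l$ be the set of pairs of admissible degree obtained by applying $l$ unstarred operators. Define $\mathcal P_l^*$ in the same way with starred operators.

We prove by induction on $l$ that $\mathcal P_l=\mathcal P_l^*$, and that the two members of each pair have the same values of all the $\varepsilon_c$ and $\varepsilon_c^*$. For $l\le1$ this follows from (R1) and (R2).

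Let $l\ge2$. By induction, an element of $\mathcal P_l$ has the form $f_af_c^*\pi$ with $\pi\in\mathcal P_{l-2}$, and $\kappa_a$ takes the same value on the two members of $\pi$.

* If $a\ne c$ or $\kappa_a\ge2$, the element equals $f_c^*f_a\pi$ by (R3).
* Otherwise $a=c$ and $\kappa_a\le1$. Admissibility forces $a\in R$. The element equals $f_a^*f_a^*\pi$, by (R2) and the exchanged (R4).

In both cases it lies in $\mathcal P_l^*$. The reverse inclusion is symmetric. Now (R1) shows that the $\varepsilon_c^*$ agree on each pair in $\mathcal P_l$. The exchanged rule shows that the $\varepsilon_c$ agree on each pair in $\mathcal P_l^*$. This completes the induction.

The crystal element in (5.2) belongs to some pair. A general member of the corresponding family is strict. ∎

## 6. Sufficiency

We now find enough simple modules to realize the roots in $\Phi$. Let $W_\Lambda\subseteq W$ be the subgroup generated by the reflections in the dimension vectors of rigid simple modules.

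**Lemma 6.1.** *For any parameter $\tau$, every balanced positive root $\beta$ equals $w[G]$, where $w\in W_\Lambda$ and $G$ has one of the following forms.*

(a) *$G$ is a rigid simple module.*

(b) *$G=G_1\oplus\dots\oplus G_m$ with $m\ge1$. The $G_t$ are pairwise non-isomorphic non-rigid simples with the same dimension vector, and $\operatorname{ext}(G_s,G_t)=0$ for $s\ne t$.*

(c) *$G=G_0\oplus G_1\oplus\dots\oplus G_m$. Here $G_1,\dots,G_m$ are as in* (b)*, and $G_0$ is a rigid simple with $\operatorname{ext}(G_0,G_t)=1$ for all $t\geq1$.*

*We may take form* (a) *if $\beta$ is real, and form* (b) *or* (c) *if $\beta$ is imaginary.*

*Proof.* We use induction on height, for all $\tau$ at once. If $\beta=e_v$, take $G=S_v$.

Suppose that $\beta$ is neither a coordinate vector nor in $\mathcal F$. Then some $s_v\beta$ is a positive root of smaller height. If $e_v$ is balanced, then $s_v\in W_\Lambda$ and $s_v\beta$ is balanced, so induction applies. Otherwise, apply induction to $s_v\beta$ with parameter $\tau\circ s_v$, and transport the result by (F2).

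Now let $\beta\in\mathcal F$. If the hypothesis of (F5) fails, then (F4) gives form (b) with $m=1$. So we may assume that one of (I)–(III) holds.

The rows of $\beta$ are nonincreasing and nonnegative. Hence its coordinates decrease strictly along each arm until they reach $0$. This excludes (II), and in (III) it gives $\beta=m\delta+e_v$.

*Case $\beta=m\delta$.* Let $l\ge1$ be least such that $l\delta$ is balanced; then $l$ divides $m$. A proper decomposition of $l\delta$ into balanced positive roots has only real terms. So (F4) provides $m/l$ non-isomorphic simples of dimension vector $l\delta$. By (F1) there are no extensions between distinct ones. This is form (b).

*Case $\beta=m\delta+e_v$ with $\delta$ balanced.* Then $e_v$ is balanced. Take $m$ simples of dimension vector $\delta$ as above, and $G_0=S_v$. Since $(\delta,e_v)=-1$, this is form (c).

*Case $\beta=m\delta+e_v$ with $\delta$ not balanced.* We verify the hypothesis of (F4). We have $p(\beta)=m$. Consider a decomposition into balanced positive roots
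$$\beta=(e_v+\eta)+\beta_1+\dots+\beta_r,\qquad r\ge1.$$
The vectors $\eta$ and $\beta_t$ are supported on the extended Dynkin subgraph, so
$$p(e_v+\eta)=\eta_u-\tfrac12(\eta,\eta)\le\eta_u,\qquad p(\beta_t)\le(\beta_t)_u.$$
The second inequality is strict if $\beta_t$ is imaginary, since then $\beta_t\ge2\delta$. So the values of $p$ sum to at most $m$.

Equality would force $\eta\in\mathbb Z\delta$ and $(\beta_t)_u=0$ for all $t$. Then $\sum\beta_t$ would be a nonzero multiple of $\delta$ vanishing at $u$, which is impossible. So (F4) gives form (b) with a single summand. ∎

**End of the proof of Theorem 1.1.** Suppose that $V(\alpha)$ occurs in $\operatorname{Sym}(N_{\rm re})\otimes V(\gamma)$, where $\gamma$ is zero or an imaginary element of $\Phi$. We may replace $N_{\rm re}$ by the finite sum $N'$ of its summands with $|\beta|\le n$.

Apply Lemma 6.1 to each of these real roots, and to $\gamma$ if it is nonzero. Let $B$ index the isomorphism classes of the following simple modules:

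* the $S_j$ for $j\in J$;
* the summands of the modules $G$;
* the rigid simples needed to write the elements $w$ as products of reflections.

This gives a frame of the kind used in Section 5, and each $w$ lifts to $W_R$. Write $\mathfrak u=\mathfrak u_R\oplus\mathfrak u_Y$, where $\mathfrak u_R$ collects the degrees supported in $R$ and $\mathfrak u_Y$ the others. Both summands are $L$-submodules.

We use the following observation. Let $d$ be a real root of $\Gamma$ such that $\varphi d$ is ordered and $|\varphi d|>0$. Then $d$ is positive and $\mathfrak n_d\subseteq\mathfrak u$. For $j\in J$ we have $(d-j,d-j)\ge4$, so $d-j$ is neither zero nor a root. Hence $\mathfrak n_d$ is spanned by a highest weight vector.

By form (a), each real root $\beta$ under consideration equals $\varphi d$ for a real root $d$ supported in $R$. So $\mathfrak u_R$ has a graded submodule isomorphic to $N'$.

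Next suppose $\gamma\ne0$, and let $b_t\in B$ be the vertex of $G_t$.

* In form (b), each $wb_t$ is a real root of $\Gamma$ with image $\gamma/m$. The product of the corresponding root vectors is a highest weight vector of weight $\gamma$ in $\operatorname{Sym}\mathfrak u_Y$.
* In form (c), $b_0+\dots+b_m=s_{b_1}\cdots s_{b_m}b_0$ is a real root of $\Gamma$. Its image under $w$ gives a highest weight vector of weight $\gamma$ in $\mathfrak u_Y$.

Neither $W_R$ nor $L$ changes the $Y$-coordinates of a degree. So $\operatorname{Sym}\mathfrak u_Y$ contains a graded copy of $V(\gamma)$ lying in admissible degrees. This is also true when $\gamma=0$.

Therefore $\operatorname{Sym}\mathfrak u=\operatorname{Sym}\mathfrak u_R\otimes\operatorname{Sym}\mathfrak u_Y$ contains a graded copy of $\operatorname{Sym}(N')\otimes V(\gamma)$ lying in admissible degrees. This copy has a highest weight vector of weight $\alpha$. Any nonzero homogeneous component of that vector is a highest weight vector of an admissible degree $d$ with $\varphi d=\alpha$.

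By Lemma 3.1, $\overline U_d\ne0$. Proposition 5.1 gives a strict module of dimension vector $\alpha$, and Lemma 2.1 gives the matrices. ∎

## 7. Applications

**Proof of Corollary 1.2.** The highest weight of a constituent of $\operatorname{Sym}N$ is an ordered nonnegative array. It is therefore the array of a tuple of classes annihilated by the chosen polynomials. Apply Theorem 1.1, letting $C_1,\dots,C_{k-1}$ vary. ∎

**Proof of Corollary 1.3.** Take $w_i=n$ and all $\xi_{ij}=0$, respectively all $\xi_{ij}=1$. Every array is then balanced, so the module $N$ is the same in both cases. Thus conditions 1 and 2 are equivalent.

Letellier [Le, Theorem 1.1.1, Proposition 1.2.1] proves the identity
$$\operatorname{Exp}\Big(\sum_{\boldsymbol\mu} P_{\boldsymbol\mu}(t)s_{\boldsymbol\mu}\Big)=1+\sum_{\boldsymbol\mu} U_{\boldsymbol\mu}(t)s_{\boldsymbol\mu}.$$
Here $\operatorname{Exp}$ is the plethystic exponential, $s_{\boldsymbol\mu}$ is the product of the Schur functions $s_{\mu^i}$ in $k$ separate alphabets, and $U_{\boldsymbol\mu}(q)$ is the multiplicity in condition 3. The polynomial $P_{\boldsymbol\mu}$ lies in $\mathbb N[t]$. It is nonzero exactly when $\boldsymbol\mu$ is a root, and it equals $1$ for real roots.

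So $U_{\boldsymbol\mu}(t)$ is the graded multiplicity of $V(\boldsymbol\mu)$ in the symmetric algebra of a graded module. That module contains each real summand of $N$ exactly once, each imaginary summand at least once, and nothing else. By Lemma 2.2(c), $U_{\boldsymbol\mu}(q)\ne0$ if and only if $V(\boldsymbol\mu)$ occurs in $\operatorname{Sym}N$. ∎

### Shitov's questions

Let $C$ be the companion matrix of $g=t^4+t^3+1$ over $\mathbb F_2$. Call a matrix over $\mathbb F_2$ *good* if it equals $P+Q$ with $P^2=P$ and $Q^3=0$. Šter [St1] proved that every matrix has such a decomposition with $Q^4=0$. Shitov [Sh] conjectured that for every $n\ge8$ some $n\times n$ matrix is not good. He also asked whether $C$ can be a block in the rational form of a good matrix.

**Proposition 7.1.** *The matrix $C^{\oplus m}\oplus0_r$ is good if and only if $r\ge m$. Hence Shitov's conjecture holds for every $n\ge8$ except possibly $10$, $11$ and $15$. Moreover, $C$ is a block of the rational form of a good matrix.*

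I do not decide the three remaining sizes. The obstruction below can also be derived from the closure theorem. The same index is the subject of [St2], which I have not been able to consult, so I claim no priority for this proposition.

*Proof.* The roots $\theta_1,\dots,\theta_4$ of $g$ form a basis of $\mathbb F_{16}$ over $\mathbb F_2$, and their sum is $1$. Use the lists $(1,0)$, $(0,0,0)$ and $(\theta_1,\dots,\theta_4,0)$ over $\overline{\mathbb F}_2$.

Let $\beta\in\Phi$ have size $s$, first row $(\rho,s-\rho)$ and third row $(m_1,\dots,m_5)$. Being balanced means that $m_1\equiv\dots\equiv m_4\equiv\rho\pmod2$. The first two rows have sums of squares at least $s^2/2$ and $s^2/3$. So $(\beta,\beta)\le2$ gives
$$s^2/5\le\sum m_j^2\le s^2/6+2,$$
and hence $s\le7$.

* If $\rho$ is even, then $\sum m_j^2\ge2s-1$. This forces $s=1$, so $m_1=\dots=m_4=0$.
* If $\rho$ is odd, then $\sum m_j^2\le10$ forces $m_1=\dots=m_4=1$. If also $m_5=0$, then $s=4$ and $(\beta,\beta)\ge10+6+4-16>2$, which is impossible.

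So $4m_5\ge m_1+\dots+m_4$ in all cases. The group $L_3$ is a torus, so this inequality passes to every weight of $\operatorname{Sym}N$. By Theorem 1.1, a good matrix $C^{\oplus m}\oplus0_r$ has $r\ge m$. Taking $m=\lfloor n/4\rfloor$ and $r=n-4m$ proves the assertion about the conjecture.

For the converse, take a basis $x,x_1,y,y_1,y_2$ of $\mathbb F_2^5$. Let $Q$ act by
$$x\mapsto x_1\mapsto0,\qquad y\mapsto y_1\mapsto y_2\mapsto0.$$
For $c\in\mathbb F_2$ define an idempotent $P$ by
$$Px=x,\qquad Py=Px_1=y,\qquad Py_1=Py_2=x+cy.$$
The characteristic polynomial of $P+Q$ is
$$(t^2+t)(t^3+t^2+ct+c)+t+1.$$

For $c=0$ this is $(t+1)g(t)$, so $C\oplus1$ is good. For $c=1$ it is $(t+1)g(t+1)$, and replacing $P$ by $1+P$ shows that $C\oplus0$ is good. Direct sums give all the cases $r\ge m$. Finally, the good matrix $C\oplus0\oplus C\oplus1$ has invariant factors $g$ and $t(t+1)g$. ∎
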